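\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Classification of generalized K\"ahler structures in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the generalized K\"ahler structures on compact four-manifolds in the remaining case, where the two complex structures induce the same orientation. Once the first complex structure and its holomorphic Poisson structure are fixed, such a structure is determined by the angle between the two complex structures and by a ray in the Aeppli cone. Both may be prescribed freely. This determines the generalized K\"ahler cone of every compact Poisson surface, K\"ahler or not, shows that each class is a single contractible Hamiltonian orbit, and gives a Calabi--Yau theorem in each class. The second complex structure is built from gauge transforms of the first on a cover by two open sets. In dimension four the equation for such a transform separates into a linear equation and a Hermitian Monge--Amp\`ere equation.
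\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A generalized K\"ahler structure \cite{GHR,Gu14} consists of a Riemannian metric $g$ and two orthogonal complex structures $I$ and $J$, whose torsion 3-forms are closed and opposite. When $J=I$ this is a K\"ahler metric, and on a compact manifold the set of all such metrics is well understood. Their classes form the K\"ahler cone, two metrics in one class differ by a potential, and by Yau's theorem the metrics in a class are parametrized by their volume forms. When $I$ and $J$ do not commute, their commutator defines a holomorphic Poisson structure, the equations become nonlinear, and each of these three statements becomes a question. Generalized K\"ahler classes and cones were introduced in \cite{BGZ,GS,ASU}, with Hamiltonian flows in the role of potentials. Which classes contain a metric? Are cohomologous metrics related by such a flow? How are the metrics in a class parametrized?

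In dimension four, the structures for which $I$ and $J$ induce opposite orientations were classified by Apostolov and Gualtieri \cite{AG}. The study of equal orientations began with \cite{Po,AGG}. On K\"ahler surfaces, examples were obtained by Hitchin \cite{Hi07}, Gualtieri \cite{Gu10} and, in general, Goto \cite{Go}. These constructions are perturbative: the Poisson structure has to be small compared with the K\"ahler class. On non-K\"ahler surfaces there are constructions for Hopf surfaces \cite{SU21}, for families of Inoue surfaces \cite{FP} and for blow-ups \cite{CG,vdLD}. Global descriptions are available under toric symmetry \cite{Bo}, and, through geometric flows, when the canonical bundle is trivial \cite{St17,AFSU,St26}. To our knowledge the three questions above have remained open otherwise, even for the projective plane with the Poisson structure of a smooth cubic. We answer them for all compact complex surfaces.

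The starting point is an idea of Bailey and Gualtieri \cite{BG}. In their integration of generalized complex structures the real Poisson structure $Q$ is held fixed, while a complex structure $I$ compatible with it is only a local choice of gauge. Other choices have the form $I+QB$, where $B$ is a closed real 2-form with
\begin{equation}\label{gauge}
BI+I^*B+BQB=0,
\end{equation}
and global objects are assembled from such transforms over an open cover. We construct $J$ from $I$ in this way. The key point is that on a surface the $(2,0)$-part of a solution $B$ is described by a single real function. If that function is \emph{prescribed}, what remains of \eqref{gauge} is a complex Monge--Amp\`ere equation, which can be solved without any smallness assumption.

To state the result, let $X=(M,I)$ be a compact connected complex surface. Let $\sigma\neq0$ be a holomorphic Poisson structure, with inverse $\Omega=\alpha+i\gamma$, and divide its zero locus into two disjoint closed parts, $D=D_+\sqcup D_-$, either of which may be empty. Let $\cG$ be the space of generalized K\"ahler structures on $X$ with Poisson structure $\sigma$ and with $J=\pm I$ along $D_\pm$. Each of them has a Hermitian form $\omega=g(I\cdot,\cdot)$ and an \emph{angle function} $p$, defined by $IJ+JI=-2p$. The function $p$ lies in the convex set $\cP$ of smooth functions which equal $\pm1$ on $D_\pm$ and for which $1-p^2$ is a smooth positive multiple of $|\sigma|^2$. The Aeppli class $[\omega]$ lies in the cone $\cK$ of classes of pluriclosed metrics, which is the K\"ahler cone when $b_1$ is even.

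\begin{thm}\label{summary}
With this notation, the following hold.
\begin{enumerate}
\item The space $\cG$ is nonempty if and only if either $b_1$ is even and one of $D_\pm$ is empty, or $b_1$ is odd, both of $D_\pm$ are nonempty, and the period \eqref{period} of $\Omega$ lies in $-i\R_{>0}$. The last condition fixes the phase of $\sigma$.
\item In these cases $(g,J)\mapsto(p,\R_{>0}[\omega])$ is a homeomorphism
\[
\cG\longrightarrow\cP\times(\cK/\R_{>0}).
\]
In particular, $\cG$ is contractible.
\item Two elements of $\cG$ are Hamiltonian equivalent if and only if they have the same ray in $\cK$ and their angle functions satisfy $\int_M(p-p')\,\alpha^2=0$.
\end{enumerate}
\end{thm}

For example, if $X$ is K\"ahler and $\sigma$ has zeros, then \emph{every} K\"ahler class contains generalized K\"ahler structures with Poisson structure $\sigma$, and those with $J=I$ along $D$ form one Hamiltonian orbit (Corollary \ref{cone}). A surface with odd $b_1$ carries a structure of the type considered here exactly when it has a disconnected anticanonical divisor (Corollary \ref{existence}). On any surface, the Ricci potential can be prescribed in each Hamiltonian class, up to a constant (Corollary \ref{calabi}).

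The proof has two parts. Sections \ref{gauge section} and \ref{sign section} use gauge transforms to reduce the problem to prescribing the exterior derivative and the volume form of a Hermitian metric, and they find the obstructions. Section \ref{existence section} solves the reduced problem, using Buchdahl's positivity criterion and the theorem of Cherrier and Tosatti--Weinkove. Hamiltonian equivalence is treated in Section \ref{ham section}. Section \ref{background} contains background, Section \ref{examples} contains examples, and Appendix \ref{appendix} collects the facts about pluriclosed forms that we need.

\begin{rem}(The angle function)
The description of these structures by three closed 2-forms, and the relation between $dp$ and the torsion, go back to \cite{AGG}. In the presence of a circle symmetry, Streets and Ustinovskiy \cite{SU22} used $p$ as a free datum in a Gibbons--Hawking ansatz. A general framework for nonlinear equations on closed 2-forms in dimension four was given by Donaldson \cite{Do}.
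\end{rem}

\begin{rem}(Scope)
When $b_1$ is even, every bihermitian metric with equal orientations is conformal to a generalized K\"ahler one \cite{AGG}, so Theorem \ref{summary} classifies these too. When $b_1$ is odd there are bihermitian metrics that are only locally conformal to generalized K\"ahler ones \cite{ABD}, and we do not treat them. The reduction in Section \ref{gauge section} is special to dimension four.
\end{rem}

\section{Generalized K\"ahler four-manifolds}\label{background}

In this section we fix conventions and recall how a Poisson structure arises from a generalized K\"ahler structure. The geometric material is from \cite{Po,AGG,Hi06}.

Throughout, $X=(M,I)$ is a compact connected complex surface, and $d^c=i(\dbar-\del)$. We regard 2-forms and bivectors as bundle maps by contracting in the first slot. Hermitian metrics are identified with their positive $(1,1)$-forms.

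\begin{defn}
A \emph{generalized K\"ahler structure} on $X$ is a Riemannian metric $g$ and a complex structure $J$, such that $I$ and $J$ are orthogonal and the forms $\omega=g(I\cdot,\cdot)$ and $\omega_J=g(J\cdot,\cdot)$ satisfy
\[
d^c_I\omega=-d^c_J\omega_J,\qquad dd^c_I\omega=0 .
\]
It is \emph{even} if $I$ and $J$ induce the same orientation, and \emph{trivial} if $J=I$ or $J=-I$.
\end{defn}

We consider only nontrivial even structures. Then $I$ and $J$ are unit vectors in the bundle of imaginary quaternions determined by $g$ and the orientation, and $p$ is their inner product. Where $|p|<1$, put $q=\sqrt{1-p^2}$. There is a unique quaternionic triple $I_1=I$, $I_2$, $I_3=I_1I_2$ with
\[
J=pI_1-qI_2 .
\]
Let $\omega_1=\omega,\omega_2,\omega_3$ be the corresponding 2-forms. The triple $J,\ qI_1+pI_2,\ I_3$ is quaternionic as well. Hence
\begin{equation}\label{forms}
\Omega=\alpha+i\gamma=\frac{\omega_2+i\omega_3}{q}
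\qquad\text{and}\qquad
\Omega_J=\beta+i\gamma,\quad \beta=\omega+p\alpha,
\end{equation}
are of type $(2,0)$ for $I$ and for $J$ respectively. Direct substitution gives
\begin{equation}\label{identities}
\omega^2=(1-p^2)\alpha^2,\qquad \omega_J=p\beta-\alpha=p\omega-(1-p^2)\alpha .
\end{equation}
The bivector $Q=\frac12[I,J]g^{-1}$ is smooth on $M$ and vanishes where $|p|=1$. Elsewhere $Q=-qI_3g^{-1}=\gamma^{-1}$, so that $I=Q\alpha$ and $J=Q\beta$.

\begin{thm}[\cite{Po,AGG,Hi06}]\label{hitchin}
The $(2,0)$-part of $Q$ with respect to either $I$ or $J$ is holomorphic for that complex structure.
\end{thm}

These $(2,0)$-parts are constant multiples of $\Omega^{-1}$ and $\Omega_J^{-1}$. So $\Omega$ and $\Omega_J$ are closed, and $\sigma=\Omega^{-1}$ extends by zero to a nonzero holomorphic section of $K_X^{-1}$. We call $\sigma$ the \emph{Poisson structure} of $(g,J)$. Its zero locus $D$ is the disjoint union of the sets $D_\pm=\{p=\pm1\}$, on which $J=\pm I$. Replacing $J$ by $-J$ changes the signs of $p$ and $\sigma$ and exchanges $D_+$ with $D_-$.

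\subsection{Angle functions}
From now on we fix $\sigma\neq0$ and a decomposition $D=D_+\sqcup D_-$ of its zero locus into closed sets. We write
\[
M^\circ=M\setminus D,\qquad M_+=M\setminus D_-,\qquad M_-=M\setminus D_+ .
\]
Locally $\sigma=s\,\del_z\wedge\del_w$ and $\Omega=\alpha+i\gamma=dz\wedge dw/s$. The bivector $Q=\gamma^{-1}$ extends smoothly by zero across $D$. Fix a Hermitian norm on $K_X^{-1}$. Then $|\sigma|^2\Omega$ is a smooth form on $M$, and $|\sigma|^2\alpha^2$ is a smooth volume form.

\begin{defn}
An \emph{angle function} is a smooth real function $p$ on $M$ such that $p=\pm1$ on $D_\pm$ and $1-p^2=u|\sigma|^2$ with $u$ smooth and positive. The set of angle functions is $\cP$.
\end{defn}

Equivalently, $(1\mp p)/|\sigma|^2$ is smooth and positive on $M_\pm$, for both signs. These conditions are convex, and a partition of unity shows that they can be met. If $p_0\in\cP$, then $\cP$ is an open convex subset of the affine space $p_0+|\sigma|^2C^\infty(M)$, to which we give the topology of $C^\infty(M)$.

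For $p\in\cP$ the form $(p\mp1)\Omega$ is smooth on $M_\pm$. Therefore $dp\wedge\Omega=\dbar p\wedge\Omega$ extends to a smooth closed $(2,1)$-form on $M$. Its de Rham class does not depend on $p$, because $(p-p')\Omega$ is smooth for $p,p'\in\cP$. We put
\begin{equation}\label{data}
\eta_p=-dp\wedge\alpha,\qquad \mu_p=(1-p^2)\alpha^2 .
\end{equation}
These are a smooth closed 3-form and a smooth volume form on $M$, and they depend smoothly on $p$.

\subsection{The Aeppli cone}
A real $(1,1)$-form $\psi$ is \emph{pluriclosed} if $dd^c\psi=0$. Its \emph{Aeppli class} $[\psi]$ is its class modulo the forms $(d\xi)^{1,1}$, with $\xi$ a real 1-form. By Stokes' theorem, the class determines the integral of $\psi$ over any compact curve, and its integral against any closed $(1,1)$-form. These classes form a finite-dimensional vector space. The classes of pluriclosed metrics, which exist by \cite{Ga}, form an open convex cone $\cK$.

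If $b_1$ is even, then $X$ is K\"ahler and $\cK$ is its K\"ahler cone (Lemma \ref{even}). If $b_1$ is odd, we fix a closed real 1-form $a$ such that the exact $(1,1)$-form
\begin{equation}\label{tau}
\tau=da^c,\qquad a^c=i(a^{0,1}-a^{1,0}),
\end{equation}
satisfies $\int\tau\wedge\omega>0$ for every pluriclosed metric $\omega$ (Lemma \ref{odd}). In both cases $\cK/\R_{>0}$ is homeomorphic to a convex slice of $\cK$.

\section{Gauge transforms on surfaces}\label{gauge section}

Gauge transforms of holomorphic Poisson structures were studied in \cite{Gu10}, and are the gluing maps of the holomorphic covers in \cite[Sections 6.1 and 7.2]{BG}. Here we first solve the algebraic equation \eqref{gauge} on a surface. We then glue two of its solutions to obtain a generalized K\"ahler structure.

\begin{lem}\label{algebra}
For a real 2-form $B$ on $M^\circ$, the following are equivalent:
\begin{enumerate}
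\item $B$ satisfies \eqref{gauge};
\item $(I+QB)^2=-1$;
\item $B=\omega+(p-1)\alpha$, for a real function $p$ and a real $(1,1)$-form $\omega$ with $\omega^2=(1-p^2)\alpha^2$.
\end{enumerate}
If $B$ is also closed, then $I+QB$ is integrable.
\end{lem}

\begin{proof}
Put $A=I+QB$. Since $QI^*=IQ$, composing the left side of \eqref{gauge} with the invertible map $Q$ gives $A^2+1$. So (1) and (2) are equivalent.

As a bundle map, $\Omega+B=\gamma(A+i)$. The endomorphism $A$ is real, so $A^2=-1$ exactly when $A+i$ has a kernel of complex dimension at least two. This is the condition $(\Omega+B)^2=0$, whose imaginary part is $\gamma\wedge B=0$. The latter says that $B=\omega+(p-1)\alpha$ with $\omega$ of type $(1,1)$. The real part then reads $\omega^2+(p^2-1)\alpha^2=0$.

Finally, the kernel of a closed form of constant rank is involutive, and the kernel of $\Omega+B$ is the $(-i)$-eigenbundle of $A$.
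\end{proof}

\begin{prop}\label{reduction}
The map $(g,J)\mapsto(p,\omega)$ is a bijection from $\cG$ to the set of pairs consisting of an angle function $p\in\cP$ and a Hermitian metric $\omega$ on $X$ such that
\begin{equation}\label{system}
d\omega=\eta_p,\qquad \omega^2=\mu_p .
\end{equation}
It is a homeomorphism, where $g$, $J$ and $\omega$ carry the $C^\infty$ topology.
\end{prop}

\begin{proof}
Let $(g,J)\in\cG$. The first identity in \eqref{identities} shows that $p\in\cP$ and $\omega^2=\mu_p$. Since $\alpha$ and $\beta=\omega+p\alpha$ are closed, $d\omega=\eta_p$. The second identity in \eqref{identities} recovers $J$ from $(p,\omega)$, so the map is injective.

Conversely, let $(p,\omega)$ solve \eqref{system}, and let $g$ be the Riemannian metric of $\omega$. Define
\begin{equation}\label{cover}
B_\pm=\pm\omega+(\pm p-1)\alpha\qquad\text{on } M_\pm .
\end{equation}
These forms are smooth, and they are closed by the first equation in \eqref{system}. By the second equation, Lemma \ref{algebra} applies to them on $M^\circ$. By continuity, $I+QB_\pm$ is an integrable complex structure on all of $M_\pm$. On the overlap $M^\circ$ we have $B_++B_-=-2\alpha$ and $Q\alpha=I$, so $I+QB_+=-(I+QB_-)$. Thus
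\[
J=\pm(I+QB_\pm)\quad\text{on } M_\pm
\]
is a complex structure on $M$, and it equals $\pm I$ along $D_\pm$.

On $M^\circ$, the forms $\omega_2=q\alpha$ and $\omega_3=q\gamma$ have the same square as $\omega$, and $\omega_2+i\omega_3$ is of type $(2,0)$. They therefore complete $\omega$ to a quaternionic triple for $g$, and
\[
J=Q(\omega+p\alpha)=-I_3(qI_1+pI_2)=pI_1-qI_2 .
\]
So $J$ is orthogonal, induces the same orientation as $I$, and has angle function $p$. Moreover, \eqref{forms} and \eqref{identities} hold with the given form $\Omega$.

It remains to compare the torsions. We have $d\omega=-dp\wedge\Re\Omega$, and \eqref{identities} gives $d\omega_J=dp\wedge\Re\Omega_J$. The form $dp\wedge\Omega$ is of type $(2,1)$ for $I$, and $dp\wedge\Omega_J$ is of type $(2,1)$ for $J$. Hence
\[
d^c_I\omega=-dp\wedge\gamma,\qquad d^c_J\omega_J=dp\wedge\gamma
\]
on $M^\circ$. These forms are closed and opposite there, and so on $M$ by continuity.

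For the topology, note that on $M_\pm$
\begin{equation}\label{divide}
\frac{1\mp p}{|\sigma|^2}=\frac{1}{1\pm p}\cdot\frac{\omega^2}{|\sigma|^2\alpha^2}.
\end{equation}
So $p\in\cP$ depends continuously on $(g,J)$. The inverse map is continuous by \eqref{identities}.
\end{proof}

\section{Signs and phases}\label{sign section}

In this section we determine when the first equation in \eqref{system} can have a positive solution. The restriction on the sets $D_\pm$ is known (see \cite{AGG,AG}); we include the short proof.

\begin{lem}\label{nonexact}
If $D_+$ and $D_-$ are both nonempty, then $\dbar p\wedge\Omega$ is not $\dbar$-exact.
\end{lem}

\begin{proof}
Suppose that it equals $\dbar\chi$, with $\chi$ a smooth $(2,0)$-form. The function $p-\chi/\Omega$ is smooth on $M$ and holomorphic on $M^\circ$, so it is constant. But it equals $\pm1$ on $D_\pm$.
\end{proof}

Suppose that $b_1$ is odd and $D\neq\emptyset$. Then all plurigenera vanish, so $X$ is of class VII, with $b_1=1$ and $H^0(K_X)=0$ \cite[Chapter VI]{BHPV}. The class of $a$ spans $H^1(M,\R)$ and is unique up to a positive factor. Define the \emph{period}
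\begin{equation}\label{period}
\zeta=\int_M dp\wedge\Omega\wedge a=\int_M\dbar p\wedge\Omega\wedge a^{0,1}.
\end{equation}
It does not depend on $p\in\cP$. From the definitions of $\eta_p$ and $a^c$,
\begin{equation}\label{pairings}
\int\eta_p\wedge a=-\Re\zeta,\qquad \int\eta_p\wedge a^c=\Im\zeta .
\end{equation}
By Lemma \ref{odd}, the form $a^{0,1}$ spans $H^{0,1}(X)$. So if $D_\pm$ are both nonempty, Lemma \ref{nonexact} and Serre duality give $\zeta\neq0$. Replacing $\sigma$ by $c\sigma$ replaces $\zeta$ by $\zeta/c$. Hence exactly one ray in $\C\sigma$ has $\zeta\in-i\R_{>0}$.

\begin{defn}
We call $(\sigma,D_+,D_-)$ \emph{realizable} if it satisfies the condition in Theorem \ref{summary}(1).
\end{defn}

\begin{prop}\label{necessary}
If $\cG\neq\emptyset$, then $(\sigma,D_+,D_-)$ is realizable. If it is realizable, then $\eta_p$ is exact for every $p\in\cP$, and for odd $b_1$ we also have $\int\eta_p\wedge a^c<0$.
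\end{prop}

\begin{proof}
Let $(p,\omega)$ solve \eqref{system}. If $b_1$ is even, the closed form $\dbar p\wedge\Omega=-2\del\omega$ is $\del$-exact, hence $\dbar$-exact by the $\del\dbar$-lemma. By Lemma \ref{nonexact}, one of $D_\pm$ is empty.

Let $b_1$ be odd. If one of $D_\pm$ were empty, one of the forms $\pm B_\pm$ would be a closed form on all of $M$ with $(1,1)$-part $\omega$. As $\tau$ is exact, this would give $\int\omega\wedge\tau=0$, which is false. So both sets are nonempty. Exactness of $\eta_p=d\omega$ gives $\Re\zeta=0$, and
\begin{equation}\label{degree}
0<\int\omega\wedge\tau=-\int d\omega\wedge a^c=-\Im\zeta .
\end{equation}

For the second assertion, if $b_1$ is even then $\eta_p=-d((p\mp1)\alpha)$, and the primitive is smooth on $M$ for a suitable sign. If $b_1$ is odd, use \eqref{pairings} and Poincar\'e duality.
\end{proof}

\section{Existence and uniqueness}\label{existence section}

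We now solve \eqref{system}. We use two analytic results, both valid on every compact complex surface.

\begin{thm}[Buchdahl \cite{Bu99,Bu00}]\label{buchdahl}
Let $\omega_G$ be a pluriclosed metric and $\psi$ a smooth real pluriclosed $(1,1)$-form. Suppose that $\int\psi^2>0$, that $\int\psi\wedge\omega_G>0$, and that $\int_C\psi>0$ for every irreducible curve $C$ of negative self-intersection. Then $\psi+dd^cf>0$ for some $f\in C^\infty(M)$.
\end{thm}

\begin{thm}[Cherrier \cite{Ch}, Tosatti--Weinkove \cite{TW}]\label{MA}
Let $\psi$ be a Hermitian metric and $\mu$ a smooth volume form. There are $f\in C^\infty(M)$ and $b\in\R$ such that $\psi+dd^cf>0$ and $(\psi+dd^cf)^2=e^b\mu$.
\end{thm}

If $\psi$ is pluriclosed, then $\int(\psi+dd^cf)^2=\int\psi^2$. In that case $b=0$ exactly when $\int\psi^2=\int\mu$.

\begin{prop}\label{solve}
Let $\eta$ be an exact real 3-form with $\dbar\eta^{2,1}=0$, let $\mu$ be a volume form, and let $r\subset\cK$ be a ray. Assume either that $b_1$ is even, or that $b_1=1$, $H^0(K_X)=0$ and $\int\eta\wedge a^c<0$. Then there is a unique Hermitian metric $\omega$ with
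\[
d\omega=\eta,\qquad\omega^2=\mu,\qquad[\omega]\in r .
\]
It depends continuously on $(\eta,\mu,r)$ in the $C^\infty$ topology, and smooth paths of data give smooth paths of metrics.
\end{prop}

\begin{proof}
Let $\cA$ be the set of real $(1,1)$-forms $\psi$ with $d\psi=\eta$. By Lemma \ref{basic}(1), any primitive of $\eta$ differs from a $(1,1)$-form by a closed form, so $\cA\neq\emptyset$. Its elements are pluriclosed, since $\dbar\del\psi=\dbar\eta^{2,1}=0$. We claim that
\begin{equation}\label{coset}
\Big\{\psi\in\cA \;:\; [\psi]\in r,\ \int\psi^2=\int\mu\Big\}=\psi_1+dd^cC^\infty(M)
\end{equation}
for a form $\psi_1$ that satisfies the hypotheses of Theorem \ref{buchdahl}.

\subsubsection*{Even first Betti number}
By Lemma \ref{even}, the ray $r$ is spanned by the class of a K\"ahler form $\nu$. By the same lemma we may subtract a closed form from any element of $\cA$ to obtain $\psi_0\in\cA$ with $[\psi_0]=0$. The elements of $\cA$ with class in $r$ are then the forms $\psi_0+t\nu+dd^cf$ with $t>0$. Their squares have integral
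\[
\int\psi_0^2+t^2\int\nu^2 .
\]
Since $\int\psi_0^2\le0$ by Lemma \ref{basic}(3), this equals $\int\mu$ for exactly one $t>0$. For this $t$, the form $\psi_1=\psi_0+t\nu$ satisfies
\[
\int\psi_1\wedge\nu=t\int\nu^2>0,\qquad\int_C\psi_1=t\int_C\nu>0
\]
for every curve $C$. This proves the claim.

\subsubsection*{Odd first Betti number}
Every $\psi\in\cA$ has the same pairing with $\tau$, namely
\[
m=\int\psi\wedge\tau=-\int\eta\wedge a^c>0 .
\]
Choose a pluriclosed metric $\omega_G$ with class in $r$, scaled so that $\int\omega_G\wedge\tau=m$. An element of $\cA$ has class in $r$ if and only if its class is $[\omega_G]$. Applying Lemma \ref{odd}(2) to $\omega_G-\psi$, we find $\psi_0\in\cA$ with $[\psi_0]=[\omega_G]$.

Two such forms differ by a closed form with zero Aeppli class. By Lemmas \ref{basic}(3) and \ref{odd}(1), the elements of $\cA$ with class in $r$ are therefore the forms $\psi_0+t\tau+dd^cf$ with $t\in\R$. Their squares have integral
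\[
\int\psi_0^2+2tm ,
\]
which equals $\int\mu$ for exactly one $t$. For this $t$, let $\psi_1=\psi_0+t\tau$. Then $\int_C\psi_1=\int_C\omega_G>0$ for every curve $C$.

To check the remaining inequality, consider $\psi_1+t'\tau$ for $t'\ge0$. Its square has positive integral, so by Lemma \ref{basic}(2) the number
\[
\int(\psi_1+t'\tau)\wedge\omega_G=\int\psi_1\wedge\omega_G+t'm
\]
is never zero. It is positive for large $t'$, hence also for $t'=0$. This proves the claim.

\subsubsection*{The Monge--Amp\`ere equation}
By Theorem \ref{buchdahl}, the set \eqref{coset} contains a metric. By Theorem \ref{MA}, it contains a metric $\omega$ with $\omega^2=\mu$. Any other solution $\omega'$ also lies in \eqref{coset}, so $\omega'=\omega+dd^cf$ with $(\omega+\omega')\wedge dd^cf=0$. The maximum principle shows that $f$ is constant.

\subsubsection*{Dependence on the data}
A primitive of $\eta$ of type $(1,1)$ can be chosen by applying fixed Green operators. Its Aeppli class can then be corrected by closed forms from a fixed finite-dimensional space, and $\nu$ can be replaced by a cohomologous form from that space. In both cases above, $t$ is a simple root of its equation. So $\psi_1$ can be chosen to depend smoothly on $(\eta,\mu,r)$.

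At a solution, the linearization of $f\mapsto(\psi_1+dd^cf)^2$ is $f\mapsto2\omega\wedge dd^cf$. As $\omega$ is pluriclosed, this is an isomorphism from $C^{k+2,1/2}/\R$ to the 4-forms of class $C^{k,1/2}$ with integral zero (see the proof of Lemma \ref{basic}). The implicit function theorem for each $k$, together with uniqueness, gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{summary}(1) and (2)]
Realizability is necessary by Proposition \ref{necessary}. Assume that it holds. For every $p\in\cP$, the form $\eta_p^{2,1}=-\frac12\dbar p\wedge\Omega$ is $\dbar$-closed, and Proposition \ref{necessary} supplies the other hypotheses of Proposition \ref{solve}. So for each $p$ and each ray $r$, the system \eqref{system} has a unique positive solution with class in $r$, depending continuously on $(p,r)$. Now apply Proposition \ref{reduction}.
\end{proof}

\begin{cor}\label{existence}
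A compact complex surface admits a nontrivial even generalized K\"ahler structure if and only if either $b_1$ is even and $H^0(K_X^{-1})\neq0$, or $b_1$ is odd and there is a disconnected effective anticanonical divisor.
\end{cor}

\begin{proof}
For even $b_1$, take $D_-=\emptyset$. For odd $b_1$, divide the components of the divisor into two nonempty sets and adjust the phase of $\sigma$. Necessity is part of Theorem \ref{summary}(1).
\end{proof}

The case of even $b_1$ is due to Goto \cite{Go}, who deforms a K\"ahler metric with Poisson structure $t\sigma$ for small $t$. The next result shows that every structure on a K\"ahler surface lies on a family of this kind, and that the family exists for all $t$.

\begin{cor}\label{degenerate}
Let $b_1$ be even and $(g,J)\in\cG$. There is a smooth family $(g_t,J_t)$, $t\in\R$, of generalized K\"ahler structures on $X$ with Poisson structure $t\sigma$, which equals $(g,J)$ at $t=1$ and is a K\"ahler structure at $t=0$.
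\end{cor}

\begin{proof}
Replacing $J$ by $-J$ if necessary, assume that $D_-=\emptyset$. Then $v=(1-p)/(1+p)$ is a smooth positive multiple of $|\sigma|^2$. Put $p_t=(1-t^2v)/(1+t^2v)$. For $t\neq0$, this is an angle function for $t\sigma$, whose inverse is $\Omega/t$. The corresponding data \eqref{data} are
\[
\eta_t=d\Big(\frac{2tv\,\alpha}{1+t^2v}\Big),\qquad\mu_t=\frac{4v\,\alpha^2}{(1+t^2v)^2}.
\]
Both are smooth for all $t$, the form $\mu_0$ is a volume form, and $\eta_0=0$. Proposition \ref{solve}, with $r=\R_{>0}[\omega]$, gives a smooth family $\omega_t$ with $\omega_0$ K\"ahler. By \eqref{identities}, the form $\omega_{J_t}=p_t\omega_t-4tv\,\alpha/(1+t^2v)^2$ is smooth in $t$ and equals $\omega_0$ at $t=0$.
\end{proof}

\section{Hamiltonian equivalence and the generalized K\"ahler cone}\label{ham section}

In this section we prove the last part of Theorem \ref{summary} and draw its consequences.

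Consider a smooth path in $\cG$. By \eqref{divide}, $\dot p$ is a smooth multiple of $|\sigma|^2$. So
\[
\dot\beta=\dot\omega+\dot p\,\alpha
\]
is a smooth closed 2-form on $M$, even though $\beta$ has poles. Differentiating $\Omega_J^2=0$ gives $\dot\beta\wedge\Omega_J=0$, so $\dot\beta$ is of type $(1,1)$ for $J$. In particular $\dot\beta\wedge\beta=0$, and with \eqref{identities} we obtain
\begin{equation}\label{flux}
\dot p\,\alpha^2=\dot\beta\wedge\alpha=-\dot\beta\wedge\omega_J .
\end{equation}

\begin{defn}
A smooth path in $\cG$ is \emph{Hamiltonian} if $\dot\beta_t=dd^c_{J_t}f_t$ for a smooth family of real functions $f_t$. Two structures are \emph{Hamiltonian equivalent} if they are joined by such a path.
\end{defn}

These are the deformations used in \cite{AGG,Hi07,Gu10}. For $V=-Q\,df$ one has $L_V\gamma=0$ and $L_V\beta=dd^c_Jf$. So along a Hamiltonian path $I$ is fixed, while $J$ moves by a Hamiltonian isotopy of $Q$.

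\begin{proof}[Proof of Theorem \ref{summary}(3)]
Along a Hamiltonian path, $\dot\omega$ is the $(1,1)$-part for $I$ of an exact form, so $[\omega]$ is constant. Since $\omega_J$ is pluriclosed for $J$, equation \eqref{flux} gives $\int\dot p\,\alpha^2=0$. The stated conditions are therefore necessary.

Conversely, suppose that two structures satisfy them. Join their angle functions by a straight segment and keep the ray fixed. Propositions \ref{reduction} and \ref{solve} give a smooth path in $\cG$ between the two structures, along which
\[
\int\dot p\,\alpha^2=0,\qquad[\dot\omega]=\lambda[\omega]
\]
for some $\lambda=\lambda(t)\in\R$.

We show that $\dot\beta$ is exact. It pairs to zero with every holomorphic 2-form on $X$. Indeed, there are none unless $D=\emptyset$, and then they are the multiples of $\Omega$, for which $\int\dot\beta\wedge\Omega=\int\dot p\,\alpha^2=0$. By Lemma \ref{basic}(1), the space $H^2(M,\R)$ is spanned by real parts of holomorphic 2-forms and by closed $(1,1)$-forms. By Poincar\'e duality, it suffices to prove that $\lambda=0$.

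If $b_1$ is odd, this holds because $\int\omega\wedge\tau$ is a positive constant, by \eqref{degree}. If $b_1$ is even, choose a K\"ahler form $\nu$ with $[\nu]=[\omega]$. The argument just given shows that $\dot\beta-\lambda\nu$ is exact. For a suitable sign, $F=\beta\mp\alpha$ is a smooth closed form on $M$ with $(1,1)$-part $\omega$. Hence
\[
\lambda\int\nu\wedge\omega=\int\dot\beta\wedge F=\mp\int\dot p\,\alpha^2=0,
\]
and again $\lambda=0$.

Thus $\dot\beta_t$ is an exact form of type $(1,1)$ for $J_t$, and $\int\dot\beta_t\wedge\omega_{J_t}=0$ by \eqref{flux}. Lemma \ref{basic}(2), applied to the surface $(M,J_t)$, gives $\dot\beta_t=dd^c_{J_t}f_t$. Normalized to have mean zero, $f_t$ is the unique solution of the linear elliptic equation $\omega_{J_t}\wedge dd^c_{J_t}f_t=\omega_{J_t}\wedge\dot\beta_t$. It is therefore smooth in $t$.
\end{proof}

In particular, each Hamiltonian class is homeomorphic to the intersection of $\cP$ with a hyperplane, and so is contractible.

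\subsection{The cone of a K\"ahler surface}
When $D_-=\emptyset$, the form $B_+$ of \eqref{cover} is a global solution of \eqref{gauge}. It is closed and has positive $(1,1)$-part, so it is a symplectic form taming $I$.

Conversely, let $B$ be a symplectic form taming $I$ and solving \eqref{gauge}. Lemma \ref{algebra} gives $B=\omega+(p-1)\alpha$ on $M^\circ$. The function $p=-\frac14\operatorname{tr}(I(I+QB))$ is smooth on $M$ and equals $1$ on $D$, and $1-p^2=\omega^2/\alpha^2$. So $p\in\cP$, and $B$ comes from an element of $\cG$. The de Rham classes of these forms make up the generalized K\"ahler cone of $(X,\sigma)$.

\begin{cor}\label{cone}
Let $b_1$ be even and $D=D_+\neq\emptyset$. A class in $H^2(M,\R)$ contains a symplectic form that tames $I$ and solves \eqref{gauge} if and only if it is a K\"ahler class. The solutions in a given class form a single Hamiltonian class, and hence a contractible space.
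\end{cor}

\begin{proof}
Since $H^0(K_X)=0$, Lemmas \ref{basic}(1) and \ref{even} identify $H^2(M,\R)$ with the space of Aeppli classes. Under this identification the class of $B_+$ is $[\omega]$, which is a K\"ahler class. Moreover $B_+^2=2(1-p)\alpha^2$. So the class of $B_+$ determines, and is determined by, its ray and the number $\int(1-p)\alpha^2$. The second assertion now follows from Theorem \ref{summary}(3).

By Theorem \ref{summary}(2), it remains to see that $\int(1-p)\alpha^2$ takes every positive value on $\cP$. Take $1-p=2c|\sigma|^2/(1+c|\sigma|^2)$ with $c>0$. The integral is continuous in $c$ and tends to $0$ as $c\to0$. As $c\to\infty$ it tends to $2\int_{M^\circ}\alpha^2$, which is infinite because $\Omega$ has a pole.
\end{proof}

\begin{rem}
The hypothesis $D\neq\emptyset$ is needed. If $D=\emptyset$, let $c\in(-1,1)$ be the mean of $p$ with respect to $\alpha^2$, and let $\kappa$ be the K\"ahler class $[\omega]$. The de Rham class of $\beta$ is $\kappa+c[\alpha]$, and $\beta^2=\alpha^2$, so $\kappa^2=(1-c^2)\int\alpha^2$. By Theorem \ref{summary}(2), the classes $\kappa$ that occur are exactly the K\"ahler classes with $\kappa^2\le\int\alpha^2$.
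\end{rem}

\subsection{Prescribing the Ricci potential}
The function
\[
\Phi=\log\frac{1-p}{1+p}
\]
on $M^\circ$ is known as the \emph{Ricci potential} (see \cite{St17,AFSU}). It plays the part that the logarithm of the volume form plays in K\"ahler geometry.

\begin{cor}\label{calabi}
Let $(g_0,J_0)\in\cG$ have Ricci potential $\Phi_0$, and let $h\in C^\infty(M)$. There are a unique constant $c$ and a unique structure Hamiltonian equivalent to $(g_0,J_0)$ whose Ricci potential is $\Phi_0+h+c$.
\end{cor}

\begin{proof}
The potential $\Phi_0+h+c$ corresponds to the function
\[
p_c=\frac{(1+p_0)-e^{h+c}(1-p_0)}{(1+p_0)+e^{h+c}(1-p_0)} .
\]
The denominator is positive on $M$, and $1-p_c^2$ is a smooth positive multiple of $1-p_0^2$, so $p_c\in\cP$. The integral $\int(p_c-p_0)\alpha^2$ is continuous and strictly decreasing in $c$. It is negative when $h+c>0$ everywhere, and positive when $h+c<0$ everywhere. So it vanishes for exactly one $c$. Apply Theorem \ref{summary}(2) and (3).
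\end{proof}

When $D=\emptyset$ we may take $\Phi$ constant. Then $\omega$ is closed and the metric is hyperk\"ahler. This is the case that was studied by flow methods in \cite{St17,AFSU}.

\section{Examples}\label{examples}

We apply the classification to the projective plane, to Hopf surfaces, and to Inoue surfaces and their blow-ups.

\subsection{The projective plane}
Let $X=\C P^2$, and let $\sigma$ vanish on any cubic $D=D_+$, possibly singular or nonreduced. The cone $\cK$ is a single ray, so $\cG\cong\cP$. Explicitly, for every $h\in C^\infty(M)$ there is exactly one generalized K\"ahler structure with Poisson structure $\sigma$ and
\[
\frac{1-p}{1+p}=e^h|\sigma|^2 .
\]
The Hamiltonian classes are labelled by the area of a line, which takes every positive value. Hitchin's construction \cite{Hi07} gives examples of small area.

\subsection{Hopf surfaces}
Let $X$ be the quotient of $\C^2\setminus\{0\}$ by $(z_1,z_2)\mapsto(\lambda_1z_1,\lambda_2z_2)$, with $0<|\lambda_j|<1$. Take
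\[
\Omega=c\,\frac{dz_1\wedge dz_2}{z_1z_2},\qquad D_+=\{z_2=0\},\qquad D_-=\{z_1=0\}.
\]
These data are realizable for exactly one ray of constants $c$. Since $b_2=0$, Lemma \ref{odd} shows that $\cK$ is a single ray. So once more each angle function belongs to exactly one structure.

When $|\lambda_1|=|\lambda_2|$, one solution is explicit. Put $R^2=|z_1|^2+|z_2|^2$ and
\[
c=-i,\qquad p=\frac{|z_1|^2-|z_2|^2}{R^2},\qquad\omega=\frac{i\,(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2)}{R^2}.
\]
Then $1-p^2=4|z_1z_2|^2/R^4$, which gives $\omega^2=\mu_p$, and
\[
\del\omega=-\frac{i}{R^4}\,dz_1\wedge dz_2\wedge(\bar z_1\,d\bar z_2-\bar z_2\,d\bar z_1)=-\tfrac12\,\dbar p\wedge\Omega .
\]
The metric is the standard locally symmetric one. It follows that the realizable constants are $c\in-i\R_{>0}$. All other elements of $\cG$ are obtained by changing $p$, and they need not have any symmetry.

\subsection{Inoue surfaces and blow-ups}
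A parabolic Inoue surface has an anticanonical divisor consisting of an elliptic curve and a disjoint cycle of rational curves. A hyperbolic Inoue surface has one consisting of two disjoint cycles \cite{Na,FP}. By Corollary \ref{existence}, all of these surfaces are generalized K\"ahler, with no restriction on the parameter of the parabolic surface.

If we blow up any point of $D$, smooth or not, then $\sigma$ lifts. The new zero locus is the proper transform of $D$ when the point has multiplicity one, and the full preimage otherwise. It is still disconnected, so the construction can be repeated at will.

On each of these surfaces, Lemma \ref{odd} shows that the space of Aeppli classes has dimension $b_2+1$. So for realizable data the Hamiltonian classes depend on $b_2+1$ real parameters: the ray in $\cK$, and the integral $\int(p-p_0)\alpha^2$ relative to a fixed $p_0\in\cP$.

\appendix

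\section{Pluriclosed forms on compact surfaces}\label{appendix}

The facts in this appendix are standard in the theory of non-K\"ahler surfaces; compare \cite{Ga,Bu99,Bu00,La}. We give them in the form used above.

\begin{lem}\label{basic}
Let $\omega_G$ be a pluriclosed metric on a compact connected complex surface.
\begin{enumerate}
\item Every real 2-form is the sum of a real $(1,1)$-form, the real part of a holomorphic 2-form, and an exact form.
\item If $\psi$ is pluriclosed and $\int\psi\wedge\omega_G=0$, then $\int\psi^2\le0$. If $\psi$ is also exact, then $\psi=dd^cf$.
\item If $\psi=(d\xi)^{1,1}$ for a real 1-form $\xi$, then $\int\psi^2\le0$. If $\psi$ is also closed, then $\psi=d\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Conjugation maps $H^0(K_X)$ injectively to $H^{0,2}(X)$, because $\int\vartheta\wedge\bar\vartheta>0$ for $\vartheta\neq0$. By Serre duality it is bijective. So the $(0,2)$-part of the given form is $\bar\vartheta+\dbar\xi$, with $\vartheta$ holomorphic and $\xi$ of type $(0,1)$. Subtract $\vartheta+\bar\vartheta+d(\xi+\bar\xi)$.

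(2) The elliptic operator $f\mapsto\omega_G\wedge dd^cf$ has index zero, and its kernel consists of the constants. Its image lies in the forms of integral zero, so it equals that space. Choose $f$ with $(\psi-dd^cf)\wedge\omega_G=0$. Then $\psi-dd^cf$ is anti-self-dual, and
\[
\int\psi^2=\int(\psi-dd^cf)^2=-\|\psi-dd^cf\|^2 .
\]
If $\psi$ is exact, the left side vanishes.

(3) We have $0=\int(d\xi)^2=\int\psi^2+2\int(d\xi)^{2,0}\wedge(d\xi)^{0,2}$, and the last term is nonnegative. If $\psi$ is closed, then $\int\psi^2=\int\psi\wedge d\xi=0$, so $(d\xi)^{2,0}=0$.
\end{proof}

\begin{lem}\label{even}
If $b_1$ is even, then every Aeppli class has a closed representative, unique modulo $dd^cC^\infty(M)$. The classes in $\cK$ are exactly those of K\"ahler forms.
\end{lem}

\begin{proof}
The surface is K\"ahler \cite{Bu99,La}, and the first statement follows from the $\del\dbar$-lemma. Write a pluriclosed metric as $\omega_G=\nu+(d\xi)^{1,1}$ with $\nu$ closed. By Lemma \ref{basic}(3),
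\[
\int\nu\wedge\omega_G=\int\nu^2\ge\int\omega_G^2>0 .
\]
Also $\int_C\nu=\int_C\omega_G>0$ for every curve $C$. By Theorem \ref{buchdahl}, $\nu+dd^cf$ is a K\"ahler form for some $f$.
\end{proof}

\begin{lem}\label{odd}
Let $b_1$ be odd.
\begin{enumerate}
\item There is a closed real 1-form $a$ such that $\tau=da^c$ satisfies $\int\tau\wedge\omega>0$ for all pluriclosed metrics $\omega$. Every exact real $(1,1)$-form equals $t\tau+dd^cf$ for some $t\in\R$ and $f\in C^\infty(M)$.
\item Suppose that $b_1=1$ and $H^0(K_X)=0$. Then $a^{0,1}$ spans $H^{0,1}(X)$, and every pluriclosed $\psi$ with $\int\psi\wedge\tau=0$ has the Aeppli class of a closed $(1,1)$-form.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For closed $a$, the form $da^c$ is locally $dd^c$ of a function, so it is of type $(1,1)$. If $da^c=dd^cf$, then $a-df$ is the real part of a closed holomorphic 1-form. Taking real parts embeds the complex vector space of closed holomorphic 1-forms in $H^1(M,\R)$, because pluriharmonic functions on $M$ are constant. As $b_1$ is odd, this embedding is not onto. So for some $a$ the form $\tau=da^c$ is not in $dd^cC^\infty(M)$.

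By Lemma \ref{basic}(2), $\int\tau\wedge\omega\neq0$ for every pluriclosed metric. These metrics form a convex set, so the sign is constant, and we make it positive by replacing $a$ with $-a$ if necessary. For the second statement, subtract a multiple of $\tau$ and apply Lemma \ref{basic}(2).

(2) Since $b_1=2h^{0,1}-1$ \cite[Chapter IV]{BHPV}, we have $h^{0,1}=1$. If $a^{0,1}=\dbar u$ for a complex function $u$, then $\tau=dd^c\Re u$, which is false. So $a^{0,1}$ spans $H^{0,1}(X)$.

By Stokes' theorem, $\int d\psi\wedge a=0$ and $\int d\psi\wedge a^c=-\int\psi\wedge\tau=0$. Together these give $\int\del\psi\wedge a^{0,1}=0$. The form $\del\psi$ is $\dbar$-closed, so Serre duality gives $\del\psi=-\dbar\chi$ for a $(2,0)$-form $\chi$. Then $\psi+\chi+\bar\chi$ is closed. By Lemma \ref{basic}(1) and the vanishing of $H^0(K_X)$, it equals $\psi'+d\xi$ with $\psi'$ a closed $(1,1)$-form. Taking $(1,1)$-parts gives $[\psi]=[\psi']$.
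\end{proof}

\end{document}
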